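# Linear connectivity forces Hamilton cycles in graphs with no large induced star

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jackson and Wormald asked in 1990 whether every $(r+1)$-connected $K_{1,r+1}$-free graph is Hamiltonian for $r\ge3$. It was not known whether any connectivity depending only on $r$ suffices, even for $r=3$. We prove that connectivity $Cr$ suffices, where $C$ is an absolute constant. This is best possible up to the value of $C$. As consequences, we prove the conjecture of Gu, Lai and Song that highly connected line graphs of bounded-rank hypergraphs are Hamiltonian, and Chvátal's toughness conjecture for the class of $K_{1,r+1}$-free graphs, for each $r$.

## 1. Introduction

Graphs are finite and simple. A graph is *$K_{1,r+1}$-free* if no vertex has $r+1$ pairwise non-adjacent neighbours. Chvátal and Erdős [4] proved that a graph of order at least three is Hamiltonian if its connectivity is at least its independence number. Jackson and Wormald [10, p. 142] asked for a local version: is every $(r+1)$-connected $K_{1,r+1}$-free graph Hamiltonian when $r\ge3$? As Kaiser and Vrána [13] note, the question was open even with $r+1$ replaced by an arbitrary function of $r$.

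### Previous results

- Every 6-connected $K_{1,3}$-free graph is Hamiltonian (Kaiser and Vrána [12]).
- Every 6-connected $K_{1,4}$-free graph that also has no induced $K_{1,4}+e$ is Hamiltonian (Ryjáček, Vrána and Wang [17]).
- Line graphs of hypergraphs of rank $r$ are $K_{1,r+1}$-free. Gu, Lai and Song [7] conjectured that some connectivity $\phi(r)$ makes them Hamiltonian. Kaiser and Vrána [13] proved this for $r=3$, with $\phi(3)=52$; see also the recent account in [16]. The cases $r\ge4$ were open.
- For general $r$, only weaker spanning structures were known. A $k$-connected $K_{1,r+1}$-free graph is $k/r$-tough. So it has a spanning closed walk visiting each vertex at most twice if $k\ge 4r$ (Ellingham and Zha [6]). It has a connected spanning subgraph with all degrees in $\{2,4\}$ if $k/r$ is large (Hasanvand [8]).

### New results

**Theorem 1.** *Let $r\ge2$. In a $10^{21}r$-connected $K_{1,r+1}$-free graph, every edge lies in a Hamilton cycle.*

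Linear growth is necessary. The graph $K_{r-1,r}$ is $(r-1)$-connected, $K_{1,r+1}$-free and non-Hamiltonian. It is also the line graph of the rank-$r$ hypergraph formed by the rows and columns of an $(r-1)\times r$ grid.

**Corollary 2.** *Let $r\ge2$ and $C=10^{21}$.*

1. *Every $C(r+1)$-connected $K_{1,r+1}$-free graph is Hamilton-connected.*
2. *Every $Cr$-connected line graph of a hypergraph of rank $r$ is Hamiltonian.*
3. *Every $Cr/2$-tough $K_{1,r+1}$-free graph of order at least three is Hamiltonian.*
4. *Every connected, locally $Cr$-connected $K_{1,r+1}$-free graph is Hamiltonian.*

*Proof.* For (1), add the edge between the two prescribed ends if it is absent; the resulting graph is $K_{1,r+2}$-free. Part (2) is immediate. For (3), a non-complete $t$-tough graph has connectivity at least $2t$. For (4), if $v$ lies in a minimum separator $S$, then $S-v$ separates the neighbourhood of $v$, so the graph is $Cr$-connected. ∎

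Part (2) proves the Gu–Lai–Song conjecture with $\phi$ of optimal order. Part (3) proves Chvátal's conjecture [3] for each class defined by a forbidden induced star. Oberly and Sumner [15] conjectured (4) with $r-1$ in place of $Cr$.

A much smaller constant suffices when the minimum degree is large.

**Theorem 3.** *For each $r\geq 2$ there is $\delta_0$ such that every $9r$-connected $K_{1,r+1}$-free graph of minimum degree at least $\delta_0$ is Hamiltonian.*

We do not obtain the exact constants proposed in [7, 10, 15].

### Method

Our proof shares some features with the argument of Long, Milans and Munaro [14] for graphs whose independence number is close to their connectivity. Following [4], they observe that the vertices at which an extremal path cannot be spliced form an independent set. They use the bound on independent sets to force large cliques, inside which a path can be reordered freely. Connectivity then attaches these cliques to the rest of the graph by matchings.

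In our setting the bound on independent sets is local. For Theorem 3 the flexible pieces are again cliques. At degree $O(r)$, Ramsey's theorem no longer supplies large cliques, so for Theorem 1 we use squares of paths. We cover the remaining vertices by paths and splice these until their ends form a few independent sets.

As in Jaeger [11], one spanning tree on the pieces gives connectivity and another corrects parity. Shan [18] recently used two such trees, realised by a matching, in dense tough graphs.

## 2. Tools

We quote one theorem. For a vertex set $T$, a *$T$-path* is a path with two distinct ends in $T$ and no interior vertex in $T$.

**Theorem 4** (DeVos, McDonald and Pivotto [5, Theorem 1.6]). *Let $T$ be a set of vertices in a connected multigraph, and suppose every edge cut separating $T$ has at least $6q+6$ edges. Then there are $q$ families of $T$-paths, with all the paths pairwise edge-disjoint, such that each family becomes a spanning tree on $T$ when every path is replaced by an edge joining its ends.*

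In [5] the conclusion is phrased as the existence of $q$ edge-disjoint $T$-connectors. Each connector contains a family as above; compare [13, Section 3.1].

The next lemma is a matroid form of Haxell's matching theorem [9]. Results of this type appear in [1] and [2, Lemma 3.2]. We include a proof.

Suppose each element of a finite matroid has a non-empty set of at most $s$ *resources*. An element *survives* a set $S$ if it has no resource in $S$. Fix an integer $\rho\geq 0$. The *deficit* of $S$ is $\rho$ minus the rank of the set of elements surviving $S$.

**Lemma 5.** *If every set $S$ of resources has deficit at most $|S|/(2s)$, then there is an independent set of $\rho$ elements with pairwise disjoint resource sets.*

*Proof.* Call an independent set *feasible* if its resource sets are pairwise disjoint. Suppose all feasible sets have size less than $\rho$.

Consider a maximum feasible set $I$ and elements $e_1,\dots,e_t$, where $t\ge0$. Let $Y_i$ be the set of elements of $I$ sharing a resource with $e_i$, and let $Y_{<i}=Y_1\cup\dots\cup Y_{i-1}$. Call $(I;e_1,\dots,e_t)$ a *configuration* if $Y_1,\dots,Y_{t-1}$ are non-empty and, for every $i$:

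- (a) $e_i$ is not spanned by $I\setminus Y_{<i}$;
- (b) $e_i$ shares no resource with $e_1,\dots,e_{i-1}$ or with any element of $Y_{<i}$.

By (b) the sets $Y_i$ are disjoint, so $t\le|I|+1$. A configuration is *terminal* if $t\ge1$ and $Y_t=\emptyset$.

Every non-terminal configuration can be extended. Indeed, put $Y=Y_{<t+1}$, and let $S$ contain exactly the resources of $e_1,\dots,e_t$ and of the elements of $Y$. Since $t\le|Y|$, we have $|S|\le2s|Y|$. The survivors of $S$ therefore have rank at least $\rho-|Y|>|I\setminus Y|$, and one of them can serve as $e_{t+1}$.

Thus every configuration extends to a terminal one. Choose a terminal configuration with $(|Y_1|,\dots,|Y_t|)$ lexicographically least. By maximality, $I+e_t$ contains a circuit $Z$. By (a), $Z$ meets $Y_{<t}$. Take the least $j$ with $Z\cap Y_j\ne\emptyset$, and take $y\in Z\cap Y_j$.

The set $I'=I-y+e_t$ is a maximum feasible set. For $i\le j$, the sets $I'\setminus Y_{<i}$ and $I\setminus Y_{<i}$ have the same span, because $Z$ avoids $Y_{<i}$. Hence $(I';e_1,\dots,e_j)$ is a configuration, with sets $Y_1,\dots,Y_{j-1},Y_j-y$. Extending it to a terminal configuration contradicts our choice. ∎

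We apply Lemma 5 to direct sums with two kinds of summand.

- A *demand* is a set of options, of which one must be chosen. It contributes $1$ to $\rho$. It contributes $1$ to the deficit if no option survives, and $0$ otherwise.
- The cycle matroid of a multigraph on $n$ vertices contributes $n-1$ to $\rho$. Its contribution to the deficit is the number of components of the surviving spanning subgraph, minus one.

The lemma then selects an option for each demand and a spanning tree in each multigraph.

We also use the standard fact that, for every even set $O$ of vertices of a tree, some subgraph of the tree has $O$ as its set of odd-degree vertices.

## 3. Proof of Theorem 3

By Ramsey's theorem there is $d=d(r)$ such that any $d$ neighbours of a vertex contain a clique of order $73$. Put $\delta_0=d+(73d)^2$. Take a maximal family of disjoint cliques of order $73$ in the given graph $G$, and let $R$ be the set of uncovered vertices. Every vertex has fewer than $d$ neighbours in $R$.

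Each $v\in R$ has neighbours in at least $73d^2$ of the cliques, and each clique has at most $73d$ neighbours in $R$. By Hall's theorem we can assign to each $v\in R$ a set of $d$ cliques in which it has neighbours, using no clique twice. Choose one neighbour of $v$ in each of its cliques. Some $71$ of these form a clique with $v$; move them into this new clique. Each old clique loses at most one vertex. So $V(G)$ is now partitioned into at least two cliques, each of order at least $72$.

Contract the cliques and take two copies of the resulting cycle matroid. The resources of an edge are its two ends in $G$.

Let $S\subseteq V(G)$. If $G-S$ is disconnected, each component has at least $9r$ neighbours in $S$, and each vertex of $S$ has neighbours in at most $r$ components. So there are at most $|S|/9$ components. At most $|S|/72$ cliques lie inside $S$. The deficit is therefore at most $2(|S|/9+|S|/72)=|S|/4$.

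Lemma 5 gives two edge-disjoint spanning trees on the cliques, whose edges together form a matching in $G$. Add edges of the second tree to the first to make all degrees even, and take an Euler tour. Each passage through a clique enters and leaves at distinct vertices. Join these directly, except that one passage through each clique also visits all its unused vertices. The result is a Hamilton cycle. ∎

## 4. Setting up the proof of Theorem 1

Fix
$$M=400,\quad J=10^4,\quad m=10^8,\quad L=Jm+1,\quad D=4mr,\quad k=10^{21}r.$$
Let $G$ be $k$-connected and $K_{1,r+1}$-free. Let $e_0$ be an edge, and let $V_0$ be the set of its two ends.

A *strip* is a sequence $z_1,\dots,z_m$ of distinct vertices in which $z_iz_j$ is an edge whenever $1\le|i-j|\le2$. Its *cells* are the pairs $\{z_i,z_{i+1}\}$.

Fix a maximal family of disjoint strips in $G-V_0$. Let $X$ be their union and let $R=V(G)\setminus X$. A list of vertices of $X$ is *separated* if its entries are distinct and no two lie in a common cell. A family of $X$-paths defines a multigraph on the chosen strips, in which each path joins the strips containing its ends.

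**Lemma 6.** *Suppose a family of vertex-disjoint $X$-paths covers $R$, has separated ends, and defines a connected multigraph on the strips. If each strip contains a positive even number of ends, then $G$ has a Hamilton cycle containing all the paths.*

*Proof.* Cut each strip into intervals containing exactly two ends each. Label the vertices of one interval $1,\dots,n$, with ends $p$ and $q\ge p+2$.

Start at $p$ and descend in steps of two to $\{1,2\}$. Cross the edge $\{1,2\}$ and ascend in steps of two to $p+1$. Continue in steps of one to $q-1$. Ascend in steps of two to $\{n-1,n\}$, cross that edge, and descend in steps of two to $q$. This is a spanning $p$–$q$ path of the interval that uses the two distinct edges $\{1,2\}$ and $\{n-1,n\}$.

These paths and the given ones form a 2-factor of $G$. Consider in turn each boundary $z_i\mid z_{i+1}$ between two intervals of a strip. If the edges $z_{i-1}z_i$ and $z_{i+1}z_{i+2}$ lie on different cycles, replace them by $z_{i-1}z_{i+1}$ and $z_iz_{i+2}$. This merges the two cycles. Different boundaries use different edges, so in the end each strip lies within one cycle. Since the multigraph on the strips is connected, there is only one cycle. ∎

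**Lemma 7.** *The set $R$ can be ordered so that each vertex has fewer than $D$ later neighbours. In particular, $G[R]$ is $D$-colourable.*

*Proof.* Suppose an induced subgraph $G'$ of $G[R\setminus V_0]$ has minimum degree at least $3mr$. By Turán's theorem, a vertex of degree $d$ in $G'$ lies in at least $d(d/r-1)/2\ge d(3m-1)/2$ triangles of $G'$. So $G'$ has more than $(m-1)|E(G')|$ triangles.

Repeatedly delete edges lying in at most $m-1$ triangles. Some edges remain, and each lies in at least $m$ remaining triangles. Starting from a remaining edge, we can greedily build a new strip, contrary to maximality.

Thus every non-empty subset of $R$ contains a vertex with fewer than $3mr+2\le D$ neighbours in that subset. Remove such vertices one at a time to obtain the order. ∎

Fix this order. Its first vertex has more than $k-D>m$ neighbours in $X$, so there are at least two strips. Put
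$$A=\{v\in R:|N(v)\cap X|\ge k/2\},\qquad B=R\setminus A.$$

**Lemma 8.** *We can assign to each $b\in B$ six three-vertex paths, consisting of earlier neighbours of $b$ in $R\setminus V_0$, so that all $6|B|$ paths are vertex-disjoint.*

*Proof.* Give each $b$ six demands whose options are such paths. The resources of a path are its three vertices.

Any set of more than $2r$ neighbours of $b$ contains a three-vertex path, since otherwise it induces a graph of maximum degree at most one and contains $r+1$ independent vertices. So if no option for $b$ survives $S$, then $b$ has at least $k/2-D-2-2r\ge k/4$ earlier neighbours in $S$. By Lemma 7 there are at most $4D|S|/k$ such vertices $b$. The deficit is at most $24D|S|/k\le|S|/6$, and Lemma 5 applies. ∎

Choose a vertex $c(b)$ on one of the six paths of $b$. Call the other five paths the *triples of $b$*, and let $U(b)$ be the set of their fifteen vertices.

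## 5. Connecting the strips

We now connect the strips many times over, while leaving room to cover the rest of $R$.

**Proposition 9.** *There are a family $\mathcal P$ of vertex-disjoint $X$-paths in $G-V_0$, a set $A^*\subseteq A$ of vertices on these paths, and $M$ neighbours in $X$ of each $a\in A^*$, called its spares, with the following properties.*

- **(P1)** *$\mathcal P$ is the disjoint union of $2M$ families, each defining a spanning tree on the strips.*
- **(P2)** *The list of all ends of paths in $\mathcal P$ and all spares is separated.*
- **(P3)** *If a vertex of $A\setminus A^*$ lies on a path of $\mathcal P$, then both its neighbours on that path lie in $A^*\cup B$.*
- **(P4)** *Each $b\in B$ has at least two triples disjoint from all paths of $\mathcal P$.*

*Proof.* We construct a subgraph of maximum degree at most three in which the strips are highly edge-connected to one another, and then apply Theorem 4.

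**Step 1: blocks and stubs.** The map $c$ is injective, and $c(b)$ is earlier than $b$. So the arcs $b\to c(b)$ partition $R$ into directed paths, called *chains*. The last vertex of a chain lies in $A$, and its other vertices lie in $B$.

Starting at the beginning of each chain, cut off *blocks* of $L$ consecutive vertices of $B$ for as long as possible. The rest of the chain is its *stub*. A stub has at most $L$ vertices and ends at a vertex of $A$, its *foot*.

In each block, divide the vertices other than the first into $J$ consecutive *segments* of $m$ vertices. Every vertex of $V_0$ or of a set $U(b)$ begins a chain, and so lies in no segment.

For $1\le j\le J$, the *$j$-nodes* are the strips and the $j$th segments of the blocks.

**Step 2: legs and links.** A *$j$-leg* from a vertex $u\notin V_0$ is a path from $u$ to a $j$-node, called its *target*, of one of four types.

- **(a)** The vertex $u$ lies in $X$. The path is $u$ alone, and the target is its strip. The resources are the cells containing $u$.
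- **(b)** The vertex $u$ lies in a $j$th segment. The path is $u$ alone, and the target is this segment. The only resource is $\{u\}$.
- **(c)** The vertex $u$ lies in a block, outside its $j$th segment. The path follows the block from $u$ to the nearest vertex of that segment, which is the target. The resources are $\{u\}$ and the block.
- **(d)** The vertex $u$ lies in a stub with foot $a$. The leg includes a choice of a separated list $x_0,\dots,x_M$ in $N(a)\cap X$. The path follows the stub from $u$ to $a$ and then takes the edge $ax_0$. The target is the strip of $x_0$, and $x_1,\dots,x_M$ are the *spares* of $a$. The resources are the stub and all cells containing some $x_i$.

A *$j$-link* consists of two $j$-legs with different targets, starting at $u$ and $v$, joined by an edge $uv$ or by a path $uwv$. In the second case we call $w$ the *middle*. It must lie in a stub and outside $V_0$, and its resource is that stub. We impose two further conditions:

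- the two legs and the middle have pairwise disjoint resource sets;
- if there is a middle $w\in A$, then $u,v\in R$.

The resources of a link are those of its legs and middle, together with each set $U(b)$ containing $u$, $v$ or $w$. Thus a link is a path between two $j$-nodes and has at most $4M+10=1610$ resources. Each resource is a set of at most $L$ vertices.

**Step 3: selecting links.** For each $j$, form the multigraph on the $j$-nodes whose edges are the $j$-links. We verify the hypothesis of Lemma 5 for the direct sum of their $J$ cycle matroids.

Let $S$ be a set of resources, and let $Y$ be their union. Then $|Y|\le L|S|$ and $|Y\cap X|\le2|S|$.

Call $a\in A$ *starved* if it has fewer than $10M$ neighbours in $X\setminus Y$. A starved vertex has at least $k/4$ neighbours in $Y\cap X$. Each vertex has at most $r$ neighbours in an independent set, so an independent set of starved vertices has size at most $8r|S|/k$. By Lemma 7, at most $8Dr|S|/k$ vertices are starved.

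Let $W$ be the set of vertices outside $Y\cup V_0$ that lie in stubs with starved feet. Then
$$|W|\le 8LDr|S|/k. \tag{1}$$

Fix $j$. Call a vertex $u$ *live* if $u\notin Y\cup W\cup V_0$, or if $u$ lies in a $j$th segment and $\{u\}\notin S$. For each non-starved $a\in A$, fix a neighbour $x(a)\in X\setminus Y$. Assign a $j$-node $\lambda(u)$ to each live vertex $u$:

- if $u\in X$, take its strip;
- if $u$ lies in a block, take the $j$th segment of that block;
- if $u$ lies in a stub with foot $a$, take the strip of $x(a)$.

Suppose $u,v$ are live and $\lambda(u)\ne\lambda(v)$. Then they lie in no common strip, block or stub. There are legs from $u$ to $\lambda(u)$ and from $v$ to $\lambda(v)$ whose resource sets are disjoint and avoid $S$. In type (d) we take $x_0=x(a)$ and choose the spares greedily outside $Y$. This is possible because at most $2M+2$ vertices of $X$ are involved, each excludes at most three choices, and $3(2M+2)<10M$. Also, no live vertex and no vertex of $W$ lies in a set $U(b)\in S$.

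Let $\Gamma$ be the multigraph on the $j$-nodes formed by the $j$-links surviving $S$. Partition the live vertices $u$ into non-empty *classes*, according to the component of $\Gamma$ containing $\lambda(u)$. We obtain two facts.

First, no edge of $G$ joins different classes, since it would give a surviving link between different components of $\Gamma$. Hence every vertex has neighbours in at most $r$ classes.

Second, each $w\in W$ has neighbours in at most $10M$ classes. Its stub is not in $S$ and contains no live vertex, so $w$ is available as a middle. If $w\in B$, all its live neighbours therefore lie in one class. If $w\in A$, all its live neighbours in $R$ lie in one class, and it has fewer than $10M$ live neighbours in $X$ because it is starved.

Let $p$ be the number of classes, and suppose $p\ge2$. By $k$-connectivity each class has at least $k$ neighbours outside itself. They all lie in $Y\cup W\cup V_0$. Using (1) and $80MD\le k$, we get
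$$(k-2)p\le r|Y|+10M|W|\le2rL|S|.$$
Hence $p\le4rL|S|/k\le|S|/m$.

A component of $\Gamma$ that corresponds to no class contains a node with no live vertex. Such a node contains at least $m/2$ members of $S$, which are cells or singletons. So there are at most $2|S|/m$ such components. In all cases, $\Gamma$ has at most $1+3|S|/m$ components.

Summing over $j$, the deficit is at most $3J|S|/m\le|S|/3220$. By Lemma 5, we can choose for each $j$ a spanning tree of $j$-links so that all chosen links have pairwise disjoint resource sets.

**Step 4: extracting paths.** Let $H_j$ be the union of the chosen $j$-links and all $j$th segments, viewed as paths. Let $H=\bigcup_jH_j$.

A vertex of $X$ has degree at most one in $H$. A stub meets at most one chosen link, so its vertices have degree at most two. A vertex $u$ of a block is incident with at most two edges of the block. Any other edge of $H$ at $u$ joins a leg starting at $u$ to the rest of its link. That link has the resource $\{u\}$, so there is at most one such edge. Thus $H$ has maximum degree at most three.

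An edge of a block lies in at most one segment and at most one leg of type (c). Every other edge of $H$ lies in just one chosen link. So each edge lies in at most two of the graphs $H_j$.

Identify each strip to a single vertex, and let $T$ be the set of these vertices. Each $H_j$ becomes a connected graph containing $T$. Thus $H$ becomes connected, and every edge cut separating $T$ has at least $J/2\ge6(2M)+6$ edges.

Theorem 4 gives a family $\mathcal P$ of edge-disjoint $X$-paths in $H$ satisfying (P1). By the degree bounds, the paths are vertex-disjoint.

Let $A^*$ consist of the feet of chosen legs of type (d) that lie on paths of $\mathcal P$, with the spares given by those legs. Property (P2) holds because the list in each leg of type (d) is separated and different legs use different cells.

A vertex of $A\setminus A^*$ on a path of $\mathcal P$ must be a middle. Its two neighbours in $H$ lie in $R$ and start legs. If such a neighbour lies in $A$, it is the foot of its leg. This proves (P3).

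Finally, the first vertex of a chain can lie in $H$ only as a middle or as the start of a leg. So $H$ avoids $V_0$. For the same reason, every link meeting $U(b)$ has $U(b)$ as a resource and meets it in at most three vertices. Hence $H$ meets at most three of the five triples of $b$, proving (P4). ∎

## 6. Completing the Hamilton cycle

Split $\mathcal P$ into families $\mathcal C$ and $\mathcal D$, each consisting of $M$ spanning trees. We use $\mathcal C$ for connectivity and $\mathcal D$ for parity. Let $V_{\mathcal C}$ and $V_{\mathcal D}$ be their sets of interior vertices.

For each $b\in B$, take two triples given by (P4). Write the first as the path $t(b)f(b)g(b)$, and choose a vertex $t'(b)$ in the second. Call these four vertices the *children* of $b$. They are earlier neighbours of $b$, and they avoid $V_0$ and the paths of $\mathcal P$. No vertex is a child of two vertices. Call the edge $f(b)g(b)$ the *anchor* of $b$.

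For $v\in V_{\mathcal C}\cup V_{\mathcal D}$, let $Q(v)$ be the path $v,t(v),t(t(v)),\dots$, stopped at its first vertex in $A$. Denote that vertex by $a(v)$. If $v\in A$, then $Q(v)$ is the single vertex $v$. Since $t$ is injective and its image avoids $\mathcal P$, these paths are pairwise disjoint, and $Q(v)$ meets $\mathcal P$ only in $v$.

Let $K$ be the set of vertices of $B$ that are next to an end on a path of $\mathcal C$. Call $Q(v)$ an *escape* if $v\in K$, and a *tail* if $v\in V_{\mathcal D}$. Escapes will let us detach a path of $\mathcal C$ from an end that obstructs another path.

### 6.1 Covering the remaining vertices

To *splice* a family of disjoint paths, repeatedly join two different paths by an edge between their ends, for as long as possible. Afterwards, ends of different paths are non-adjacent. So the list of ends splits into two independent sets, each taking one end from each path. A one-vertex path contributes its vertex twice to this list.

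**The family $\mathcal F_1$.** Obtain $R_0$ from $R$ by removing $V_{\mathcal C}$ and the vertices of all tails and escapes. A child of $b$ lies in $R_0$ unless it is $t(b)$ and $b$ lies on a tail or an escape. Hence $R_0$ contains $V_0$, the ends of all anchors, and all children of vertices in $B\cap R_0$.

On the vertex set $R_0$, start with the matching formed by $e_0$ and all anchors. Process the vertices $b\in B\cap R_0$ from latest to earliest. When $b$ is reached, it has degree at most one. Add $bt(b)$, and also $bt'(b)$ if needed to give $b$ degree two.

Each added edge goes to a previously isolated child, so no cycle arises. Vertices of $A$ receive degree at most one. We have therefore partitioned $R_0$ into paths with ends in $A$. Splice them to obtain a family $\mathcal F_1$. Its paths contain $e_0$ and every anchor.

**The family $\mathcal F_2$.** Take a maximal matching $\Pi$ in the graph induced by $\{a(v):v\in K\}$. Call $v,v'\in K$ *partners* if $a(v)a(v')\in\Pi$. Splice the edges of $\Pi$, viewed as paths. Then add each unmatched vertex $a(v)$, $v\in K$, as a one-vertex path. Call the resulting family $\mathcal F_2$. The unmatched vertices are independent, so the list of ends of $\mathcal F_2$ splits into four independent sets.

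**Pairing tails.** Take a maximal matching $\Pi'$ in the graph induced by $\{a(v):v\in V_{\mathcal D}\setminus A^*\}$. Its unmatched vertices form an independent set $I$.

### 6.2 Choosing attachments

Create an *ordinary demand* for each entry in the lists of ends of $\mathcal F_1$ and $\mathcal F_2$, and for each vertex of $I$. Its options are the neighbours in $X$ of the vertex concerned, of which there are at least $k/2$. These demands come from seven independent sets. So each vertex of $X$ is an option for at most $7r$ of them.

Create a *special demand* for each $a\in A^*$, whose options are its $M$ spares. No vertex of $A^*$ has an ordinary demand.

A vertex $x\in X$ *hits* an end $y$ of a path in $\mathcal P$ if some cell contains both $x$ and $y$; this includes the case $x=y$. We then also say that $x$ hits the path. By (P2), $x$ hits at most two ends.

Two paths of $\mathcal P$ are *related* if they are equal, or if one contains the partner of a vertex of the other. Each path contains at most two vertices of $K$, and so is related to at most three paths.

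The resources of an option $x$ are the cells containing $x$ and all paths related to a path hit by $x$. There are at most eight. Take the direct sum of the demands and the cycle matroids defined by $\mathcal C$ and $\mathcal D$ on the strips. In these two matroids, each path has itself as its only resource.

Let $S$ be a set of resources. A cell excludes two vertices of $X$ as options, and a path excludes at most $3\cdot2\cdot3=18$. So at most $18|S|$ vertices are excluded. The contributions to the deficit are bounded as follows.

- The ordinary demands contribute at most $7r\cdot18|S|/(k/2)$.
- The special demands contribute at most $18|S|/M$, since the sets of spares are disjoint.
- Each cycle matroid contributes at most $|S|/M$, since one of its $M$ disjoint spanning trees loses at most that many edges.

The deficit is at most
$$\left(\frac{252r}{k}+\frac{20}{M}\right)|S|\le\frac{|S|}{16}.$$
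Lemma 5 gives a vertex of $X$ for each demand, called its *port*, and spanning trees $\mathcal C_0\subseteq\mathcal C$ and $\mathcal D_0\subseteq\mathcal D$. From now on, "hit" means hit by a port. Disjointness of the resource sets gives:

- **(Q1)** The list of ports is separated.
- **(Q2)** Each path of $\mathcal P$ has at most one hit end.
- **(Q3)** No path of $\mathcal C_0\cup\mathcal D_0$ is related to a hit path.

For (Q2), two ports cannot hit the same path. One port cannot hit both ends, since these lie in different strips.

The *port edge* of a demand joins its vertex in $A$ to its port.

### 6.3 Assembling the paths

Let $F_0$ be the graph on $V(G)$ formed by:

- the paths of $\mathcal F_1$, $\mathcal F_2$ and $\mathcal C$;
- all tails and the matching $\Pi'$;
- the port edges of all ordinary demands and of all vertices in $A^*\cap V_{\mathcal D}$.

By (P2) and (P3), no port edge and no edge of $\Pi'$ lies on a path of $\mathcal P$. In particular, $F_0$ contains no edge of a path of $\mathcal D$.

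In $F_0$, vertices of $V_{\mathcal D}$ have degree one, interior vertices of escapes have degree zero, and all other vertices of $R$ have degree two. Moreover, $F_0[R]$ has no cycle. Its components are the paths of $\mathcal F_1\cup\mathcal F_2$, interiors of paths of $\mathcal C$, single or paired tails, and isolated vertices.

We modify $F_0$ in three steps.

**Step 1: detach the hit ends of $\mathcal C$.** For each hit end $y$ of a path of $\mathcal C$, let $v$ be its neighbour on that path.

- If $v\in X$, delete $yv$.
- If $v\in A$, then $v\in A^*$ by (P3). Replace $yv$ by the port edge of $v$.
- If $v\in B$, then $v\in K$. Mark $v$, and mark its partner if it has one.

For each marked vertex $v$, delete one edge of its path that joins $v$ to an end. Choose the hit end if $v$ is next to one; this is unambiguous by (Q2). Then add the escape $Q(v)$. For each marked pair of partners $v,v'$, delete $a(v)a(v')$. For each marked $v$ without a partner, delete one of the two port edges at $a(v)$.

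The interior vertices of the added escapes now have degree two. All other degrees in $R$ are unchanged. By (Q3), the paths of $\mathcal C_0$ are untouched.

**Step 2: correct the degrees and parities.** Colour the edges of each path of $\mathcal D$ alternately with two colours, and add one colour class. For a one-edge path, one class is empty. If the path has a hit end, add the class that avoids that end.

Either class gives each interior vertex exactly one new edge. So every vertex of $R$ now has degree two, except for the interior vertices of unused escapes. Those are isolated and lie in $B$.

Every edge at a vertex $x\in X$ is now a port edge with port $x$, or the terminal edge of a path of $\mathcal P$ with unhit end $x$. By (P2), (Q1) and the definition of hitting, all vertices of $X$ have degree at most one, and those of degree one are separated.

The number of degree-one vertices is even. Hence the set $O$ of strips containing an odd number of them has even size. By (Q3), we may use either colour class on each path of $\mathcal D_0$. Changing the class on such a path changes the parity of exactly its two end strips. Choose a subgraph of the tree $\mathcal D_0$ whose set of odd-degree vertices is $O$, and change the class on its paths.

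Call the resulting graph $F$. It retains the degree and separation properties above, and every strip contains an even number of its degree-one vertices.

**Step 3: absorb cycles and isolated vertices.** Apart from isolated vertices of $X$, the components of $F$ are $X$-paths, cycles inside $R$, and isolated vertices of $B$. The paths of $\mathcal F_1$, extended by their port edges, have not been changed. So $e_0$ and all anchors lie on $X$-paths of $F$.

We claim that every cycle $Z$ of $F$ contains an edge $bt(b)$ with $b\in B$. Since $F_0[R]$ has no cycle, $Z$ contains an edge of an escape or an edge of a path of $\mathcal D$. An edge of an escape already has the required form.

Suppose $Z$ contains an edge of a path of $\mathcal D$. Both its ends lie in $V_{\mathcal D}$. Neither lies in $A^*$, because every vertex of $A^*\cap V_{\mathcal D}$ is joined in $F$ to its port. By (P3), one end is a vertex $b\in B$. The first edge $bt(b)$ of its tail belongs to $F$, and hence to $Z$. This proves the claim.

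For each cycle $Z$, choose such an edge $bt(b)$ and delete it. Replace the anchor $f(b)g(b)$ by the path that goes from $f(b)$ to $t(b)$, follows the rest of $Z$ to $b$, and ends at $g(b)$. For each isolated $b\in B$, replace its anchor by the path $f(b)\,b\,g(b)$.

The vertices $b$ used here lie in different components of $F$, so different replacements use different anchors. Each replacement inserts one component into an $X$-path without changing the ends of that path.

We now have vertex-disjoint $X$-paths that cover $R$ and contain $e_0$. Their ends are separated, and each strip contains an even number of ends. The family includes the spanning tree $\mathcal C_0$, and there are at least two strips. So it defines a connected multigraph, and every strip contains an end. Lemma 6 gives a Hamilton cycle through $e_0$. This proves Theorem 1. ∎
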